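# The domain wall of the Heisenberg chain melts on the scale $\sqrt{t\log t}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start the isotropic spin-½ Heisenberg chain with all spins up on the left and all spins down on the right. We prove that the magnetization transferred by time $t$ is asymptotic to $\sqrt{t\log t/(4\pi)}$, and we determine the limiting profile. The proof compares the dynamics with multiparticle hopping operators that have the same Bethe eigenfunctions.

## 1. Introduction

Consider the quantum spin chain on $\mathbb Z$ with Hamiltonian
$$H=\tfrac12\sum_y(1-P_{y,y+1})=\sum_y\big(\tfrac14-\vec S_y\cdot\vec S_{y+1}\big),$$
where $P$ exchanges two spins. Call an up spin a *particle*. Initially the sites $y\le0$ are occupied and the others are empty. Let $Q_x(t)$ be the random outcome of measuring, at time $t$, the number of particles at sites $y>x$. Its law does not depend on the sign of $H$.

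### Previous results

The growth rate of $Q_0(t)$ has been disputed.

- Simulations by Gobert, Kollath, Schollwöck and Schütz [1] and by Ljubotina, Žnidarič and Prosen [2] suggested an exponent near $3/5$.
- Stéphan [3] computed the return probability and argued from it that the exponent is at most $1/2$.
- Misguich, Mallick and Krapivsky [4] found their data compatible with both $\sqrt t$ and $\sqrt t\,(1+d\log t)$. They posed the scale and the shape of the profile as open problems.
- Gamayun, Miao and Ilievski [5] found logarithmically enhanced diffusion for the classical Landau–Lifshitz equation. Misguich, Pavloff and Pasquier [6] gave numerical and variational evidence for a logarithmic correction in the quantum chain.
- Saenz, Tracy and Widom [7] and Krajnik [8] obtained exact formulas for the fastest particles. The asymptotics in those papers concern distances of order $t$, not the melting region.

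To my knowledge, even the exponent $1/2$ had not been proved for the quantum chain.

### The new result

Put
$$N=\log t,\qquad n=\sqrt{t/N},\qquad L=nN=\sqrt{t\log t},$$
$$q_\kappa(v)=\tfrac12\big(\sqrt{v^2+\kappa^2}-v\big),\qquad \kappa_*=\pi^{-1/2}.$$

**Theorem.** *For every $v_0>0$,*
$$\lim_{t\to\infty}\ \sup_{|x|\le v_0L}\ \mathbb E\,\Big|\frac{Q_x(t)}{L}-q_{\kappa_*}\Big(\frac xL\Big)\Big|=0 .$$

In particular,
$$\mathbb E\,Q_0(t)\sim\sqrt{\frac{t\log t}{4\pi}} .$$
Summation by parts gives the profile: for $g\in C_c^1(\mathbb R)$,
$$\frac1L\sum_x g(x/L)\,\langle\sigma^z_x(t)\rangle\longrightarrow-\int g(v)\frac{v\,dv}{\sqrt{v^2+1/\pi}} .$$

For comparison with numerics, the local exponent of $\sqrt{t\log t}$ is $0.586$ at $t=325$. The fit in [4] over $300\le t\le350$ gave about $0.582$.

### Method

Our method has a parallel in Lee's analysis [9] of the multiparticle hopping asymmetric diffusion model. There, a dynamics that moves many particles at once can be diagonalized with a two-body Bethe factor. Its current can then be found by treating the two sides of the observation point separately. At the symmetric point, Lee's two-body factor is that of $H$.

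We use unitary multiparticle hopping operators with this factor (§2). Cutting them at the origin shows which spectral phases transport few particles (§§3–4). Up to such phases, $e^{-itH}$ is a finite product of hopping operators and their inverses (§§5–6). This gives the upper bound. A maximum principle gives the matching lower bound (§7).

We use the following standard results, stated where needed: the Yang–Baxter equation, the coordinate form of Bethe vectors, the Babbitt–Thomas completeness theorem, the Lieb–Robinson bound, and asymptotics of Weber functions.

## 2. Multiparticle hopping operators

Write $Q=Q_0$ for the number operator of the right half-line. All operators below conserve the total number of particles, and we apply them only to states where this number is bounded.

### Lines

A *line* $\alpha$ has a size $m\ge1$ and a rapidity $\tau$. It carries the spin-$m/2$ representation, with basis $|k\rangle$, $0\le k\le m$, where $k$ counts particles. A site is a line of size $1$ and rapidity $0$.

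For lines of sizes $m,m'$ and $u=\tau_\alpha-\tau_\beta$, let
$$R_{\alpha\beta}=R(u)=\sum_{s=0}^{\min(m,m')}\Pi_s\prod_{l=0}^{s-1}\frac{u-i(\frac{m+m'}2-l)}{u+i(\frac{m+m'}2-l)},$$
where $\Pi_s$ projects onto total spin $\frac{m+m'}2-s$. These matrices satisfy the Yang–Baxter equation [10]. They are unitary for real $u$ and contractions for $\operatorname{Im}u\ge0$, and $R(u)^{-1}=R(-u)$.

For $m'=1$, put $u_m=u+i(m+1)/2$. Then
$$R(u)=\frac{u+i/2+i\vec S\cdot\vec\sigma}{u_m},\qquad R|k,\downarrow\rangle=d_k|k,\downarrow\rangle+c_k|k-1,\uparrow\rangle, \tag{1}$$
where $d_k=1-ik/u_m$ and $c_k=i\sqrt{k(m+1-k)}/u_m$. Note that
$$1-|d_k|^2=\frac{k(m+1-k+2\operatorname{Im}u)}{|u_m|^2}>0\qquad(k\ge1,\ \operatorname{Im}u>-\tfrac12). \tag{2}$$

For a list $A=(\alpha_1,\dots,\alpha_s)$, put $R_{Ay}=R_{\alpha_1y}\cdots R_{\alpha_sy}$. For two lists, the Yang–Baxter equation gives an ordered product $R_{AB}$ of the $R_{\alpha\beta}$ such that, for every further line $y$,
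$$R_{AB}R_{Ay}R_{By}=R_{By}R_{Ay}R_{AB}. \tag{3}$$

Define
$$\mathcal I_A=\lim_{\ell\to\infty}R_{A0}\cdots R_{A,-\ell}|0\rangle_A,\qquad 
\mathcal O_A=\lim_{\ell\to\infty}\langle0|_AR_{A\ell}\cdots R_{A1},\qquad U_A=\mathcal O_A\mathcal I_A .$$
Each is the product of the corresponding operators for single lines. For one line we write $U_m(\tau)$. It moves particles to the right, at most $m$ across each bond, and $U_1(0)$ is the right shift.

In a matrix element for one line, all but boundedly many sites contribute a factor $d_k$. By (2), the matrix elements decay exponentially in the distance travelled by the particles. So the limits exist strongly, are bounded on $\ell^1$, $\ell^2$ and $\ell^\infty$, and are analytic for $\operatorname{Im}\tau>-\frac12$.

For real rapidities, $\mathcal I_A$ and $\mathcal O_A$ are unitary, because a line passing through empty sites, in either direction, becomes empty with probability tending to one.

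Applying (3) along the right half-line gives $\mathcal O_A\mathcal O_B=\mathcal O_B\mathcal O_AR_{AB}$. Hence, for real rapidities, we have the *cutting identity*
$$U_B^{-1}U_A=\mathcal I_B^{-1}\mathcal O_A\;R_{AB}\;\mathcal O_B^{-1}\mathcal I_A . \tag{4}$$

### Strings

Let $\xi(\lambda)=(\lambda-i/2)/(\lambda+i/2)$. The Bethe functions are
$$\Psi_\lambda(x_1<\dots<x_M)=\sum_{\sigma\in S_M}\prod_{a<b}\frac{\lambda_{\sigma a}-\lambda_{\sigma b}-i}{\lambda_{\sigma a}-\lambda_{\sigma b}}\prod_a\xi(\lambda_{\sigma a})^{x_a}. \tag{5}$$
A *string* of size $k\ge1$ is a point $\zeta=\lambda+ik/2$ with real centre $\lambda$. Its *roots* are $\lambda+i(\frac{k+1}2-j)$ for $1\le j\le k$.

Babbitt and Thomas [11] proved that the functions (5), with roots forming strings of total size $M$, are a complete orthogonal system of generalized eigenfunctions. They identify the $M$-particle space unitarily with an $L^2$ space of string configurations, whose measure is absolutely continuous in the centres. There $H$ is multiplication by $\sum_{\rm roots}(2\lambda^2+\frac12)^{-1}$.

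We call multiplication operators in this representation *diagonal*. For a bounded Borel function $f$ on strings, let $Y(f)$ be multiplication by $\sum_\zeta f(\zeta)$. Write $f_k(\lambda)=f(\lambda+ik/2)$ and $f_0=0$.

**Lemma 1.** *$U_m(\tau)$ is diagonal, with eigenvalue $\prod_{\rm roots}\dfrac{\lambda-\tau+im/2}{\lambda-\tau-im/2}$.*

*Proof.* By analyticity we may take $\tau$ real. On a finite ordered set of lines, the components of the algebraic Bethe vector [12] are given by (5), with weakly ordered positions and with $\xi(\lambda)^p$ replaced by
$$\prod_{p'<p}(\lambda-\tau_{p'}-im_{p'}/2)\prod_{p'>p}(\lambda-\tau_{p'}+im_{p'}/2).$$
This holds up to constants depending only on the occupation numbers. By the Yang–Baxter equation, an $R$-matrix maps this vector to the one with two adjacent lines interchanged.

Move our line from the left end of $[-\ell,\ell]$ to the right end. Take a component in which it ends empty and the particles end at fixed sites. Divide by $\prod(\lambda^2+\frac14)^\ell$. The result is $\prod(\lambda-\tau+im/2)\,\Psi_\lambda$.

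For almost every string configuration, all components of the normalized initial vector are bounded uniformly in $\ell$. Indeed, in each nonzero term of (5) the roots of a string appear in order of increasing imaginary part. The partial products of their $\xi$'s then have modulus at least $1$, and the full product has modulus $1$.

By (2), the terms in which the line starts occupied therefore tend to zero as $\ell\to\infty$. The other terms converge to $\prod(\lambda-\tau-im/2)\,U_m(\tau)\Psi_\lambda$. ∎

A string $\lambda+ik/2$ contributes to this eigenvalue the factor
$$\prod_{j=1}^{\min(m,k)}\frac{\tau-\lambda-iy_j}{\tau-\lambda+iy_j},\qquad y_j=\frac{m+k+1}2-j\ge\frac12 . \tag{6}$$

For real $\tau$, define $X_m(\tau)=-iU_m(\tau)^{-1}U_m'(\tau)$. These are infinite-volume versions of the charges of [13]. The same string contributes $\mathcal K_{mk}(\tau-\lambda)$ to $X_m(\tau)$, where
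$$\mathcal K_{mk}(s)=\sum_j\frac{2y_j}{s^2+y_j^2},\qquad 
\widehat{\mathcal K}_{mk}(p)=2\pi\,\frac{e^{-|p||m-k|/2}-e^{-|p|(m+k)/2}}{2\sinh(|p|/2)} .$$
Thus $2\cosh(p/2)\widehat{\mathcal K}_{mk}-\widehat{\mathcal K}_{m+1,k}-\widehat{\mathcal K}_{m-1,k}=2\pi\delta_{mk}$. Summation by parts gives the string–charge duality of [14]:
$$Y(g)=\frac1{2\pi}\sum_{m\ge1}\int(\mathcal Lg)_m(\tau)X_m(\tau)\,d\tau, \tag{7}$$
$$(\mathcal Lg)_m(\tau)=g_m(\tau+\tfrac i2)+g_m(\tau-\tfrac i2)-g_{m+1}(\tau)-g_{m-1}(\tau).$$
This holds if each $g_m$ is bounded and band-limited (has compactly supported Fourier transform), $\|g_m\|_\infty\to0$, and $\sum_m\int|(\mathcal Lg)_m|<\infty$.

## 3. The commutator of a charge with $Q$

Take two lines $\alpha,\beta$ of size $m$. Let $j\in\{0,\dots,m\}$ be their total spin and $k_\beta$ the occupation of $\beta$. Put
$$\gamma_m=\sum_{l=1}^m\frac1l,\qquad h=2(\gamma_m-\gamma_j),\qquad \rho(u)=\prod_{l=j+1}^m\frac{l+iu}{l-iu}.$$
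Then $R(u)=P\rho(u)$ and $\rho'(0)=ih$.

Let $\Gamma(\tau_1,\tau_2)=\mathcal O_\beta(\tau_2)^{-1}\mathcal I_\alpha(\tau_1)$. It brings $\alpha$ to the origin from the left and $\beta$ from the right. Continue it using $\mathcal O_\beta(\tau_2)^{-1}=\mathcal O_\beta(\bar\tau_2)^*$. It is then analytic for $\operatorname{Im}\tau_1>-\frac12$, $\operatorname{Im}\tau_2<\frac12$, and a contraction for $\operatorname{Im}\tau_1\ge0\ge\operatorname{Im}\tau_2$.

For real $\tau$ and $|\operatorname{Im}u|<\frac12$, identity (4) becomes
$$\Gamma(\tau,\tau+u)\,U_m(\tau)^{-1}U_m(\tau+u)=\rho(u)\,\Gamma(\tau+u,\tau). \tag{8}$$
Write $\Gamma=\Gamma(\tau,\tau)$, which is unitary, and set
$$\Lambda_m(\tau)=\Gamma^*\frac m{j+1}\Gamma\ \le\ m.$$

**Lemma 2.** *$X_m(\tau)$ changes $Q$ by at most $m$, and*
$$\pm i[Q,X_m(\tau)]\le3\Lambda_m(\tau),\qquad \pm i[Q,\Lambda_m(\tau)]\le m\Lambda_m(\tau).$$

*Proof.* Differentiating (8) at $u=0$ gives
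$$X_m=\Gamma^*h\Gamma-i\Gamma^*\partial_1\Gamma+i\Gamma^*\partial_2\Gamma.$$
Each of the last two terms acts on one half-line and commutes with $Q$. Also $\Gamma Q=(Q+k_\beta)\Gamma$. This proves the first claim and shows that $[Q,X_m]=\Gamma^*[k_\beta,h]\Gamma$.

The spin component $k_\beta-m/2$ has norm $m/2$ and changes $j$ by at most one. Hence, for a function $F(j)$ and a vector $w$ with spin-$j$ components $w_j$,
$$|\langle w,[k_\beta,F]w\rangle|\le\frac m2\sum_{j<m}|F(j)-F(j+1)|\,\big(\|w_j\|^2+\|w_{j+1}\|^2\big).$$
Apply this to $F=h$ and to $F=m/(j+1)$. ∎

### Approximating the initial state

We need states with finitely many particles. A second sharp wall would spoil the constants, so we turn the spins gradually.

Let $\varphi=\varphi_{J,W}$ be the following product state. The spins are down outside $(-JW,0]$. That interval consists of $J$ plateaus of length $W$. On the $l$-th plateau from the left, the spins are rotated from down by the angle $\pi l/J$ about a fixed horizontal axis. In particular, they are up on $(-W,0]$.

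By the Lieb–Robinson bound [15], the law and mean of $Q_x$ in $e^{-itH}\varphi$ converge, as $W\to\infty$, to those of $Q_x(t)$. Indeed, local expectations converge, and the expected number of particles beyond a distant site is small uniformly in $W$.

Write
$$\operatorname{Lim}=\limsup_{J\to\infty}\ \limsup_{W\to\infty},$$
always taken at fixed $t$. Call a vector $\chi$ *admissible* if $\chi=e^{i\sigma Q}V\varphi$, where $V$ is a diagonal unitary and $|\sigma|\le1/n$.

**Lemma 3.** *Fix $m\ge1$ and $\tau\in\mathbb R$.*

*(a) $0\le\langle X_m(\tau)\rangle_\varphi\le(J+1)\gamma_m$. As $W\to\infty$, this expectation converges to a number in $[\gamma_m,(1+3/J)\gamma_m]$.*

*(b) $\operatorname{Lim}\sup_{\chi\ {\rm admissible}}\langle\Lambda_m(\tau)\rangle_\chi\le Ce^{m/n}\sqrt m$, with $C$ absolute.*

*Proof.* Follow the reduced state of a line as it crosses $\varphi$. On each plateau, and on the right half-line, let $k$ count the line's spins that oppose the local direction. By rotation invariance, (1) applies in this basis.

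(a) The number $k$ performs a Markov chain that steps from $k$ to $k-1$ with probability $|c_k|^2$. A site reached in state $k$ contributes $\langle -iR^{-1}R'\rangle=k/|u_m|^2$. So a plateau entered in state $k$ contributes at most
$$\sum_{l=1}^k\frac1{m+1-l}=\gamma_m-\gamma_{m-k}\le\frac km\gamma_m,$$
and an infinite plateau contributes exactly $\gamma_m-\gamma_{m-k}$.

As $W\to\infty$, the line leaves each plateau aligned with it. It therefore enters each finite plateau with $k$ binomial with parameters $m$ and $p=\sin^2(\pi/2J)\le3/J^2$. It enters the right half-line with $k=m$. This proves (a).

(b) Repeat the computation at rapidity $\tau+y-i/3$, with $y$ real. Now $R^*R\ge1$, so the trace of the unnormalized reduced state increases along a plateau. By (2), weight entering in state $k$ is eventually multiplied by
$$w_k=\prod_{l=1}^k\frac{|c_l|^2}{1-|d_l|^2}=\prod_{l=1}^k\frac{m+1-l}{m+1-l-2/3}\le w_m\le Cm^{2/3}.$$
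Thus $\|U_m(\tau+y-i/3)\varphi\|^2\le w_m^{J+1}$. As $W\to\infty$, this squared norm converges, locally uniformly in $y$, to $w_m(1+O_m(J^{-2}))^J$. Consequently
$$\operatorname{Lim}\ \sup_y e^{-y^2}\|U_m(\tau+y-i/3)\varphi\|\le Cm^{1/3}. \tag{9}$$

First let $\chi=V\varphi$. The norms in (9) are unchanged if $\varphi$ is replaced by $\chi$. From the product defining $\rho$, we have $|\rho(u)|\ge1$ for $-\frac13\le\operatorname{Im}u\le0$, and
$$|\rho(y-i/3)|\ge e^{h/3-C_0y^2}$$
with $C_0$ absolute. On the strip $-\frac13\le\operatorname{Im}u\le1$, consider the vector-valued function
$$F(u)=e^{-(C_0+1)u^2}\,e^{(1+iu)h/4}\,\Gamma(\tau+u,\tau)\chi .$$
It is analytic and bounded: use contractivity when $\operatorname{Im}u\ge0$, and (6) and (8) when $\operatorname{Im}u\le0$.

On the upper edge, $\|F\|\le C$. On the lower edge, (8) bounds $\|F\|$ by $C$ times the supremum in (9). The three-lines theorem gives weight $3/4$ to the lower edge, so
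$$\operatorname{Lim}\ \sup_V\|e^{h/4}\Gamma V\varphi\|^2\le C(m^{2/3})^{3/4}=C\sqrt m .$$
Since $e^{h/2}\ge(m+1)/(j+1)$, this proves (b) when $\sigma=0$. By Lemma 2 and Gronwall's inequality, applying $e^{i\sigma Q}$ multiplies $\langle\Lambda_m\rangle$ by at most $e^{m|\sigma|}$. ∎

## 4. Phases that transport few particles

Say that a bounded real function $f$ on strings has *cost at most $c$* if there is an operator $\mathcal M\ge0$ with
$$\pm i[Q,Y(f)]\le\mathcal M,\qquad \operatorname{Lim}\sup_{\chi\ \rm admissible}\langle\mathcal M\rangle_\chi\le c.$$
Cost bounds add when functions are added.

**Lemma 4.** *Suppose $f$ has cost at most $c$. Let $\psi'=V\varphi$ with $V$ a diagonal unitary, and let $\psi=e^{iY(f)}\psi'$. Then, for $|\sigma|\le1/n$,*
$$\operatorname{Lim}|\langle Q\rangle_\psi-\langle Q\rangle_{\psi'}|\le c,\qquad 
\operatorname{Lim}|\langle e^{i\sigma Q}\rangle_\psi-\langle e^{i\sigma Q}\rangle_{\psi'}|\le|\sigma|c .$$

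*Proof.* Differentiate along the path $e^{isY(f)}\psi'$, $0\le s\le1$. The first bound is immediate. For the second, use
$$[e^{i\sigma Q},Y]=\int_0^\sigma e^{is'Q}\,i[Q,Y]\,e^{i(\sigma-s')Q}\,ds'$$
and the polarization bound $|\langle a,[Q,Y]b\rangle|\le\frac12(\langle\mathcal M\rangle_a+\langle\mathcal M\rangle_b)$. ∎

Partition the set of strings into boxes
$$\Delta=\{\lambda+ik/2:\ r\le k<2r,\ \ lr\le\lambda<(l+1)r\},\qquad r=r_\Delta\in\{1,2,4,\dots\},\ l\in\mathbb Z.$$
Put
$$\|f\|_*=\sum_\Delta r_\Delta\Big(1+\frac{r_\Delta}n\Big)\sup_\Delta|f|.$$
Summing first over $l$ and then over $r$ shows that
$$\big\|(n+|\zeta|)^{-3}\big\|_*\le Cn^{-2}\log n. \tag{10}$$

The next estimate does not depend on how rapidly $f$ oscillates.

**Lemma 5.** *A bounded real Borel function $f$ has cost at most $C\|f\|_*$, with $C$ absolute.*

*Proof.* First let $|f|\le1_\Delta$.

*Step 1: $Y(f)$ changes $Q$ by at most $2r$.* For band-limited Schwartz functions supported on sizes less than $2r$, this follows from (7) and Lemma 2. Our $f$ is a bounded almost-everywhere limit of such functions, and the corresponding operators converge strongly.

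*Step 2: a majorant.* Fix a smooth $a\ge1_{[1,2]}$ supported in $(\frac12,3)$, and a band-limited Schwartz function $b\ge1_{[0,1]}$. Put $g_m(\lambda)=a(m/r)\,b(\lambda/r-l)$ and $Z_\Delta=Y(g)$. Then $\pm Y(f)\le Z_\Delta$.

The function $\mathcal Lg$ vanishes for $m>4r$ and is bounded by $Cr^{-2}(1+|\tau/r-l|)^{-2}$. So $\sum_m\int|\mathcal Lg|\le C$, and Lemma 2 gives
$$\|[Q,Z_\Delta]\|\le Cr. \tag{11}$$
By Lemma 3(a) and the identity $2\gamma_m-\gamma_{m+1}-\gamma_{m-1}=\frac1{m(m+1)}$,
$$\operatorname{Lim}\langle Z_\Delta\rangle_\varphi=\frac1{2\pi}\sum_m\frac1{m(m+1)}\int g_m\le C. \tag{12}$$
By (11), $\langle Z_\Delta\rangle_\chi\le\langle Z_\Delta\rangle_\varphi+Cr/n$ for admissible $\chi$.

*Step 3: the commutator.* Fix a real Schwartz function $\nu$ with $\int\nu(s)e^{isq}ds=iq$ for $|q|\le2$. By Step 1,
$$i[Q,Y(f)]=\int r^2\nu(rs)\,e^{isQ}Y(f)e^{-isQ}\,ds .$$
Using (11), we obtain
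$$\pm i[Q,Y(f)]\le\int r^2|\nu(rs)|\,(Z_\Delta+Cr|s|)\,ds\le Cr(Z_\Delta+1).$$

For general $f$ with $\|f\|_*<\infty$, take $\mathcal M=C\sum_\Delta r_\Delta\sup_\Delta|f|\,(Z_\Delta+1)$ and use (12).

It remains to justify passing the two limits through this sum. Lemma 3(a) bounds $\langle Z_\Delta\rangle_\varphi$ by $C(J+1)\gamma_{4r}$, and bounds its limit as $W\to\infty$ by $C\gamma_{4r}$. At fixed $t$ we have $\gamma_{4r}\le4n(1+r/n)$, so dominated convergence applies twice. ∎

**Lemma 6.** *Let $f:\mathbb C\to\mathbb R$ be smooth, zero on $\mathbb R$, and harmonic for $|z|\ge C'n$. Suppose that all its partial derivatives of order $s\le4$ are bounded by $C'n^{3/2}(n+|z|)^{-1-s}$. Then $f$ has cost $O(n)$, with a constant depending only on $C'$.*

*Proof.* Convolve $f$ in $\operatorname{Re}z$ with a fixed real Schwartz function whose Fourier transform is compactly supported and equals $1$ near $0$. Call the result $g$. Taylor's formula gives
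$$g=f+O\big(n^{3/2}(n+|z|)^{-5}\big),\qquad \mathcal Lg=-\tfrac14\nabla^2f+O\big(n^{3/2}(n+|z|)^{-5}\big).$$
By Lemma 5 and (10), $f-g$ has cost $O(1)$.

For $g$, use (7) and Lemma 2, with $\mathcal M=\frac3{2\pi}\sum_m\int|\mathcal Lg|\,\Lambda_m\,d\tau$. Since $\Lambda_m\le m$, the error term in $\mathcal Lg$ contributes $O(1)$.

The term $\nabla^2f$ is $O(n^{-3/2})$ and is supported in $|z|\le C'n$. By Lemma 3(b) and the reverse Fatou lemma, it contributes $O(n^2\cdot n^{-3/2}\cdot n^{1/2})=O(n)$. ∎

## 5. Rational approximation of the one-particle phase

From now on, $v=x/L$ with $|v|\le v_0$, and $t\to\infty$. Fix $\kappa>0$, $K\ge2v_0+4$ and a small $\eta>0$. Constants in $O(\cdot)$ and constants $c>0$ may depend on these parameters, but not on $t$ or $x$. The letter $C$ denotes absolute constants. Put
$$\omega=-v-\frac nz,\qquad \mathcal R_s=\{|\operatorname{Re}\omega|<sK,\ |\operatorname{Im}\omega|<s\eta\}.$$
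The map $z\mapsto\omega$ preserves the upper half-plane. Let $\Omega_s$ be the preimage of $\mathcal R_s$ in the Riemann sphere. It contains $z=\infty$. Note that
$$\frac{N\omega^2}2=\frac t{2z^2}+\frac xz+\frac{Nv^2}2 . \tag{13}$$

### Weber functions

Let $E(a,s)$ be the standard complex solution of $E''+(s^2/4-a)E=0$ [16, Ch. 19]. Write $g^*(\omega)=\overline{g(\bar\omega)}$, and define
$$g_-(\omega)=2^{-1/2}N^{1/4}E(-N\kappa^2/4,\sqrt N\omega),\qquad g_+(\omega)=i\,g_-^*(-\omega),$$
$$f_\pm=e^{\pm iN\omega^2/4}g_\pm,\qquad \epsilon=t^{-\pi\kappa^2/4},\qquad S(\omega)=\tfrac12\int_0^\omega\sqrt{s^2+\kappa^2}\,ds.$$
Both $g_\pm$ are entire solutions of $g''+\frac{N^2}4(\omega^2+\kappa^2)g=0$. We use three classical facts.

**(W1)** For fixed $N$, as $\omega\to\infty$ in the closed upper half-plane, $f_\pm=O(|\omega|^{-1/2})$ and $f_\pm'=O(|\omega|^{1/2})$. Moreover $|f_\pm(iy)|\asymp y^{-1/2}$ as $y\to\infty$.

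**(W2)** $g_+=\sqrt{1+\epsilon^2}\,g_--\epsilon\,g_-^*$.

**(W3)** If $\eta$ is small enough, then uniformly on $\mathbb R\cup\mathcal R_5$, with constants $c_\pm$ of modulus one,
$$g_\pm=c_\pm(\omega^2+\kappa^2)^{-1/4}e^{iNS}\big(1+O(1/N)\big),\qquad g_\pm'=iNS'g_\pm\big(1+O(1/N)\big).$$

Facts (W1) and (W2) are the large-argument expansion and the connection formula [16, Ch. 19]. Fact (W3) is the Liouville–Green approximation [17, Ch. 6]. For $g_-$ it is applied along the curves $\operatorname{Im}S=\text{const}$, which run to $+\infty$ and avoid $\pm i\kappa$. For $g_+$ it follows by reflection.

The threshold $\kappa_*$ arises because $\epsilon=n^{-1/2+o(1)}$ exactly when $\kappa=\kappa_*$.

### The approximation

Identify a line of size $m$ and real rapidity $\tau$ with the string $\alpha=\tau+im/2$. For a list $A$, let $D_A$ be its total size, and put
$$b_A(z)=\prod_{\alpha\in A}\frac{z-\alpha}{z-\bar\alpha}.$$

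**Lemma 7.** *Let $\kappa>\kappa_*$, and let $\eta$ be small enough in terms of $\kappa$ and $K$. For large $t$ there are finite lists $A,B$ of strings outside $\Omega_3$ such that*
$$D_A=Lq_\kappa(v)+O(n),\qquad D_B=D_A+x,$$
*and, uniformly on $\Omega_3$,*
$$\frac{b_A(z)}{b_B(z)}=\exp\Big(\frac{it}{2z^2}+\frac{ix}z\Big)\big(1+O(n^{-1/2})\big). \tag{14}$$

*Proof.* By (W2) and (W3), $g_+/g_-=1+O(\delta)$ on $\mathbb R\cup\mathcal R_5$, where
$$\delta=\epsilon\exp\big(2N\sup_{\mathcal R_5}|\operatorname{Im}S|\big)+N/n.$$
Since $\pi\kappa^2>1$, a small enough $\eta$ gives $\delta=O(n^{-1/2})$.

*Step 1: Blaschke products.* By (W1), $f_\pm$ is bounded in the upper half-plane and has no singular inner factor. So it is the product of a Blaschke product $b_\pm$ and an outer function.

Suppose $u$ is real on $\mathbb R$, satisfies $|u|\le\delta'\log(2+|\omega|)$ there, and extends analytically to $\mathcal R_5$ with $|u|\le\delta'$. Deform the contour in the Schwarz integral. This shows that the outer function of modulus $e^u$ has a logarithm that extends analytically to $\mathcal R_4$, where it equals an imaginary constant plus $O(\delta')$.

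Apply this to $u=\frac12\log(g_\pm g_\pm^*)$ with $\delta'=O(1)$, and to the difference of these two functions with $\delta'=O(\delta)$. It follows that $b_\pm$ has no zeros in $\mathcal R_4$, and that
$$(\arg b_\pm)'(-v)=Nq_\kappa(\pm v)+O(1),\qquad b_+/b_-=\text{const}\cdot e^{iN\omega^2/2}(1+O(\delta))\ \text{ on }\mathcal R_4 .$$

In the variable $z$, the function $b_\pm$ is a constant times $\prod(z-\zeta)/(z-\bar\zeta)$, with zeros $\zeta=\lambda+i\ell/2$ outside $\Omega_4$. Expanding at $z=\infty$ gives
$$\sum\ell=Lq_\kappa(\pm v)+O(n).$$

*Step 2: making the sizes $\ell$ integers.* Points $z\in\Omega_3$ satisfy $|z|\ge n/(4K)$ and lie at distance at least $cn$ from all zeros and poles. Treat each of the two products as follows.

The zeros with $|\zeta|\ge n/(8K)$ have $|\omega|\le9K$. There are $O(N)$ of them by Jensen's formula, because $|g_\pm(0)|\asymp1$ and the differential equation gives $|g_\pm|\le e^{O(N)}$ on fixed discs. Round each of their sizes to the nearest integer. This changes the product by a factor $1+O(N/n)$.

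Among the other zeros, discard all but finitely many, so that the discarded sizes sum to at most $1$. This changes the product by a factor $1+O(1/n)$.

Order the remaining zeros by $\lambda$. Let $s_k$ be the partial sums of their sizes, and replace $\ell_k$ by $m_k=\lfloor s_k\rfloor-\lfloor s_{k-1}\rfloor$. For these zeros,
$$\log\frac{z-\zeta}{z-\bar\zeta}=-\frac{i\ell}{z-\lambda}+\mathcal E,\qquad \partial_\ell\mathcal E=O(\ell/n^2).$$
The partial sums of $m_k-\ell_k$ are bounded by $1$. By Abel summation, the sum of the first terms changes by $O(1/n)$. The sum of the terms $\mathcal E$ changes by $O(L/n^2)=O(N/n)$.

Delete all zeros whose size is now $0$. We obtain $A$ from $b_+$ and $B$ from $b_-$, and the total sizes have changed by $O(N)$.

*Step 3: normalization.* By (13) and evaluation at $z=\infty$, (14) holds. Cauchy's estimate for the coefficient of $1/z$ gives $D_B-D_A-x=O(\sqrt n)$. Add $O(\sqrt n)$ copies of the string $i/2$ to one list to make this difference zero. Each copy contributes a factor $1+O(1/n)$, so (14) still holds. ∎

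## 6. Reduction to finitely many lines

Fix $\kappa>\kappa_*$, and take $A,B$ from Lemma 7. Put
$$\psi=U_1(0)^{-x}e^{-itH}\varphi,\qquad \psi'=U_B^{-1}U_A\varphi .$$
The law of $Q$ in $\psi$ is the law of $Q_x$ in $e^{-itH}\varphi$.

**Lemma 8.** *We have $\psi=e^{iY(\Theta)}\psi'$ for a function $\Theta$ of cost at most $CL/K+O(n)$.*

*Proof.* By Lemma 1, the diagonal unitary taking $\psi'$ to $\psi$ is the product, over all roots $z$, of
$$\exp\Big(\frac{-it}{2z^2+1/2}\Big)\,\xi(z)^x\,\frac{b_A(z)}{b_B(z)}=\frac{F(z+i/2)}{F(z-i/2)}. \tag{15}$$
Here, using $D_B=D_A+x$,
$$F(z)=e^{t/(2z)}\prod_{\mu\text{ root of }B}(1-\mu/z)\prod_{\mu\text{ root of }A}(1-\mu/z)^{-1}.$$
The product over the roots of a string telescopes. So we need $e^{i\Theta(\zeta)}=F(\zeta)/F(\bar\zeta)$ for almost every $\zeta$, and $\Theta$ is determined modulo $2\pi$.

By (14), the function (15) equals $e^{i\theta(z)}$ on $\Omega_3$, where $\theta$ is analytic, real on $\mathbb R$, and $O(n^{-1/2})$. It vanishes to second order at $\infty$, because $D_B=D_A+x$. Let $G$ be the primitive of $2\theta$ on $\Omega_3$ that vanishes at $\infty$. It is real on $\mathbb R$. By the Schwarz lemma and Cauchy's estimates,
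$$G^{(s)}(z)=O\big(n^{3/2}|z|^{-1-s}\big)\quad\text{on }\Omega_2,\qquad 0\le s\le4. \tag{16}$$

The region $\Omega_2$ contains
$$\Omega'=\{|z|\ge n/\eta\}\ \cup\ \{|\operatorname{Re}z|\ge n/K,\ |\operatorname{Im}z|\le\eta n/K^2\}.$$
We claim that for strings in $\Omega'$,
$$\Theta(\zeta)\equiv\operatorname{Im}G(\zeta)+O(Nn^2|\zeta|^{-3})\pmod{2\pi}. \tag{17}$$

In the second part of $\Omega'$, the whole segment $[\bar\zeta,\zeta]$ lies in $\Omega'$. For $\zeta=\lambda+ik/2$, the sum of $\theta$ over the roots is the midpoint rule for
$$\int_{-k/2}^{k/2}\theta(\lambda+iy)\,dy=\operatorname{Im}G(\zeta).$$
So (16) gives (17) there.

For the first part, note that all roots $\mu$ satisfy $|\mu|\le n/(3\eta)$ and that there are $O(L)$ of them. Hence $G_0=2\log F$ is analytic and $O(Nn^2/|z|)$ for $|z|\ge n/(2\eta)$, and $\Theta\equiv\operatorname{Im}G_0$ there. For $|z|\ge n/\eta$, (15) gives
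$$G'(z)=-i\big(G_0(z+i/2)-G_0(z-i/2)\big)=G_0'(z)+O(Nn^2|z|^{-4}).$$
Integrating from $\infty$ proves (17).

Choose a cutoff $\chi_0$, a fixed smooth function of $z/n$, that is supported in $\Omega'$ and equals $1$ on
$$\Omega''=\{|z|\ge2n/\eta\}\ \cup\ \{|\operatorname{Re}z|\ge2n/K,\ |\operatorname{Im}z|\le\eta n/(2K^2)\}.$$
By (16) and Lemma 6, $\chi_0\operatorname{Im}G$ has cost $O(n)$.

Choose the representative $\Theta=\chi_0\operatorname{Im}G+f$ with $|f|\le\pi$. By (17) and (10), the restriction of $f$ to $\Omega''$ contributes $O(N^2)$ to $\|f\|_*$. The strings outside $\Omega''$ lie in two kinds of boxes:

- For each dyadic $r\le\eta n/(2K^2)$, they meet boxes whose sides sum to at most $6n/K$. There are at most $N$ such values of $r$.
- They meet $O(1)$ larger boxes, each of side $O(n)$.

Thus $\|f\|_*\le CL/K+O(n)$, and Lemma 5 completes the proof. ∎

Define the finite-dimensional state
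$$\Xi=R_{AB}\,|\text{full}\rangle_A|\text{empty}\rangle_B ,$$
and let $k_A$ be the number of particles on the lines of $A$.

**Lemma 9.** *As $W\to\infty$, the law and mean of $Q$ in $\psi'$ converge to those of $k_A$ in $\Xi$.*

*Proof.* Apply (4) to $\varphi$. The right half-line is empty, so the lines of $B$ arrive at the origin empty.

The lines of $A$ arrive after crossing $W$ occupied sites. At each such site, either their number of holes decreases or the operator $\langle\uparrow|R_{Ay}|\uparrow\rangle$ acts. This operator is triangular, since it can only pass holes to lines that meet the site later. Its diagonal entries are products of the $d_k$, with $k$ now counting holes. By (2), they have modulus less than $1$ unless there are no holes. So the lines of $A$ arrive full with probability tending to one.

After $R_{AB}$ has acted, $\mathcal O_A$ deposits exactly $k_A\le D_A$ particles on the right half-line. The operator $\mathcal I_B^{-1}$ does not affect that half-line. ∎

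In particular, we have the deterministic upper bound
$$0\le k_A\le D_A=Lq_\kappa(v)+O(n). \tag{18}$$

## 7. The lower bound

**Lemma 10.** $\langle k_A\rangle_\Xi\ge L\big(q_{\kappa_*}(v)-C/K\big)-o(L)$.

*Proof.* Introduce a probe line $p$ of size $1$ and rapidity $z$. Put $T_A(z)=R_{Ap}^{-1}$ and $T_B(z)=R_{Bp}^{-1}$. These are products of matrices $R(z-\tau_\alpha)$. Define
$$\Phi_+(z)=\langle\downarrow\otimes\,\Xi,\ T_A(z)\downarrow\otimes\,\Xi\rangle,\qquad 
\Phi_-(z)=\langle\uparrow\otimes\,\Xi,\ T_B(z)\uparrow\otimes\,\Xi\rangle .$$
Both are rational and bounded by $1$ in the upper half-plane. By (1),
$$\Phi_+(z)=1-i\langle k_A\rangle_\Xi/z+O(z^{-2})\qquad(z\to\infty). \tag{19}$$

*Step 1: a relation on the real axis.* Let $\omega\in[-K,K]$. Then $z$ is real and at distance at least $cn$ from every string in $A$ and $B$. The total sizes are $O(L)$. Hence moving $z$ by at most $1$ changes $b_A$, $b_B$ and $T_A$ by $O(L/n^2)=O(N/n)$.

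With the probe up, $T_A$ fixes the full state. The unitary $T_B$ preserves the state with the probe up and $B$ empty with amplitude $b_B(z+i/2)$. This amplitude has modulus $1-O(N/n)$. By (3), $T_AT_BR_{AB}=R_{AB}T_BT_A$. Therefore
$$T_AT_B(\uparrow\otimes\,\Xi)=b_B(z)\,(\uparrow\otimes\,\Xi)+O(\sqrt{N/n}). \tag{20}$$

Consider the map $M\mapsto\sigma^yM^{\mathsf T}\sigma^y$, with transposition in the probe only. It sends $\vec\sigma$ to $-\vec\sigma$, exchanges the two diagonal entries, and reverses products over distinct lines. By (1), it sends $R(\tau_\alpha-z)$ to $R(z-i-\tau_\alpha)/b_\alpha(z-i/2)$. Thus
$$\big(T_A(z)^{-1}\big)_{\uparrow\uparrow}=T_A(z-i)_{\downarrow\downarrow}\,/\,b_A(z-i/2).$$

Apply $T_A^{-1}$ to (20) and pair with $\uparrow\otimes\,\Xi$. This gives $\Phi_+=(b_A/b_B)\Phi_-+O(\sqrt{N/n})$. Now use (13) and (14), and absorb a constant of modulus one into $\Phi_-$. We obtain
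$$\Phi_+=e^{iN\omega^2/2}\Phi_-+O(\sqrt{N/n}),\qquad -K\le\omega\le K. \tag{21}$$

*Step 2: a maximum principle.* Fix $0<\kappa'<\kappa_*$. In this step, $g_\pm,f_\pm,S,\epsilon$ are defined with $\kappa'$ in place of $\kappa$. Then $\sqrt{N/n}=o(\epsilon)$. We use these functions in the manner of a parabolic-cylinder parametrix in nonlinear steepest descent [18].

Let $\Upsilon(\omega)$ be the outer function of modulus $1$ on $[-K,K]$ and modulus $\epsilon$ on the rest of $\mathbb R$. Its Poisson representation gives
$$-\log|\Upsilon(\omega)|\le CN\operatorname{Im}\omega/K\qquad(|\omega+v|\le1,\ \operatorname{Im}\omega>0).$$
Put $a_\pm=e^{\mp iN\omega^2/4}\,\Upsilon\,\Phi_\pm$. By (21), for large $t$ we have $|a_\pm|\le1$ and $|a_+-a_-|\le2\epsilon$ almost everywhere on $\mathbb R$.

The Wronskian $\mathcal W=g_+g_-'-g_-g_+'$ is constant, and $|\mathcal W|\asymp N\epsilon$ by (W2) and (W3). Define
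$$p_0=\frac{a_+g_-'-a_-g_+'}{\mathcal W},\qquad p_1=\frac{a_-g_+-a_+g_-}{\mathcal W},$$
so that $a_+=p_0g_++p_1g_+'$.

Since $a_\pm g_\mp=\Upsilon\Phi_\pm f_\mp$, and similarly for the derivatives, (W1) shows that $(\omega+i)^{-1/2}p_0$ and $Np_1$ are bounded analytic functions on the upper half-plane, for each $t$. By (W2), (W3) and $|a_+-a_-|\le2\epsilon$, their boundary values are $O(1)$ uniformly in $t$. So they are $O(1)$ throughout the half-plane.

By (W3), it follows that $|\Upsilon\Phi_+|=O(|f_+|)$ in a fixed upper half-disc about $\omega=-v$. There
$$\log|f_+|=-N\operatorname{Im}(\omega^2/4+S)+O(1).$$
The function $\omega^2/4+S$ is real on $\mathbb R$ and has derivative $q_{\kappa'}(v)$ at $-v$. Hence, in that half-disc,
$$-\log|\Phi_+|\ge N\operatorname{Im}\omega\,\big(q_{\kappa'}(v)-C/K-O(|\omega+v|)\big)-O(1). \tag{22}$$

*Step 3: extracting the mean.* Let $\zeta$ run over the zeros of $\Phi_+$ in the upper half of the $z$-plane. Let $I=-\int_{\mathbb R}\log|\Phi_+(\tau)|\,d\tau$. The inner–outer factorization and (19) give
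$$\langle k_A\rangle_\Xi=2\sum\operatorname{Im}\zeta+I/\pi.$$
The same factorization gives, for every $y>0$,
$$-\int_{\mathbb R}\log|\Phi_+(\tau+iy)|\,d\tau=2\pi\sum\min(y,\operatorname{Im}\zeta)+I\ \le\ \pi\langle k_A\rangle_\Xi .$$

Fix a large $y_0$ and take $y=ny_0$. Since $-\log|\Phi_+|\ge0$, we may restrict the integral to $z=n(s+iy_0)$ with $|s|\le y_0^2$. On this segment, $|\omega+v|\le1/y_0$ and $\operatorname{Im}\omega=y_0/(s^2+y_0^2)$. By (22),
$$\pi\langle k_A\rangle_\Xi\ge2L\arctan(y_0)\,\big(q_{\kappa'}(v)-C/K-O(1/y_0)\big)-O(ny_0^2).$$
Divide by $L$. Let $t\to\infty$, then $y_0\to\infty$, and finally $\kappa'\uparrow\kappa_*$. ∎

## 8. Proof of the theorem

Write $q=q_{\kappa_*}(v)$. All estimates below are uniform for $|v|\le v_0$. Since $0\le q_\kappa(v)-q\le\kappa-\kappa_*$, the bound (18) and Lemma 10 give
$$\big\langle\,|k_A/L-q|\,\big\rangle_\Xi\le C(K^{-1}+\kappa-\kappa_*)+o(1).$$

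Combine this with Lemmas 4, 8 and 9, and with the convergence of the approximating states noted in §3. For each fixed real $s$, taking $\sigma=s/L$ in Lemma 4, we obtain
$$\big|\mathbb E\,Q_x(t)/L-q\big|\le C(K^{-1}+\kappa-\kappa_*)+o(1),$$
$$\big|\mathbb E\,e^{is(Q_x(t)/L-q)}-1\big|\le C|s|(K^{-1}+\kappa-\kappa_*)+o(1).$$

The left sides do not depend on $K$ or $\kappa$. Let $t\to\infty$, and then let $K\to\infty$ and $\kappa\downarrow\kappa_*$. It follows that $Q_x(t)/L-q$ tends to zero in probability and that its mean tends to zero. Since $Q_x(t)\ge0$, its negative part is uniformly bounded. Hence it tends to zero in $L^1$. ∎
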